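\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumitem}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\FF}{\mathbf F}
\newcommand{\PP}{\mathbf P}
\newcommand{\Afp}{\mathbf A_f^p}
\newcommand{\gfr}{\mathfrak g}
\newcommand{\ifr}{\mathfrak i}
\newcommand{\pfr}{\mathfrak p}
\newcommand{\Lfr}{\mathfrak L}
\newcommand{\Xcal}{\mathcal X}
\newcommand{\Ycal}{\mathcal Y}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Ascr}{\mathscr A}
\newcommand{\Hec}{\mathsf G}
\newcommand{\Fr}{\mathsf F}
\newcommand{\Ver}{\mathsf V}
\newcommand{\VV}{\mathbb V}
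\newcommand{\XX}{\mathbf X}
\newcommand{\GZip}{\mathop{\text{$G$-{\tt Zip}}}\nolimits}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}

\title{Hasse invariants, zip period maps and Griffiths--Schmid varieties modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every simple group $G$ and every cocharacter $\mu$, we construct an analogue of the special fiber of a Shimura variety at sufficiently ramified primes of totally real fields. It is a tower of irreducible, normal, projective varieties of dimension $\langle 2\rho,\mu\rangle$ with a prime-to-$p$ Hecke action. Outside a subset of codimension at least two, it has a smooth, surjective, Hecke-invariant period map to the stack $\GZip^\mu$. The cocharacter need not be minuscule, and $G$ may be of type $G_2$, $F_4$ or $E_8$. This gives a characteristic $p$ answer to the question of Goldring--Koskivirta on the algebraicity of Griffiths--Schmid manifolds.

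There are two applications: (1) All zip strata and their Hasse invariants are realized on these varieties. (2) Serre's letter to Tate extends to the definite groups of type $G_2$, $F_4$ and $E_8$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
\renewcommand{\thesubsection}{I.\arabic{subsection}}

Goldring and Koskivirta \cite{GK} study three kinds of objects attached to a reductive group $G$ and a cocharacter $\mu$:
\begin{enumerate}[label=(\Alph*)]
\item Shimura varieties. They are algebraic and have Hecke correspondences, but they require $\mu$ to be minuscule.
\item The stacks $\GZip^\mu$. They are algebraic and exist for all $\mu$, but they have finitely many points and no Hecke correspondences.
\item Griffiths--Schmid manifolds. They have Hecke correspondences and allow non-minuscule $\mu$, but in the non-classical case they are not algebraic \cite{GRT}.
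\end{enumerate}
The introduction of \cite{GK} asks for an algebro-geometric framework for (C), and proposes to view (B) as period domains in characteristic $p$. What this analogy lacks is the arithmetic quotient: a variety with Hecke correspondences and a smooth period map onto $\GZip^\mu$. For data of Hodge type, the special fiber of the Shimura variety is such a variety, and the applications in \cite{GK} rest on that fact. This paper constructs such varieties for all simple $G$ and all $\mu$.

\subsection{Griffiths--Schmid varieties modulo $p$}\label{sec-data}
\subsubsection{The data}
Let $G$ be an adjoint Chevalley group with irreducible root system, Lie algebra $\gfr$ and Coxeter number $h$. Let $\theta$ be the Chevalley involution. It inverts the maximal torus and sends the root vector $X_\alpha$ to $-X_{-\alpha}$. Let $\mu\neq0$ be any dominant cocharacter, and put
\[
m=\max_\alpha\,\langle\alpha,\mu\rangle,\qquad N=\langle2\rho,\mu\rangle=\sum_{\alpha>0}\langle\alpha,\mu\rangle .
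\]
Fix a prime $p>h$ and let $k=\overline{\FF}_p$. Let $F$ be a totally real field and $\pfr$ a prime of $F$ with residue field $\FF_p$ and uniformizer $\pi$. We assume that its ramification index $e$ satisfies
\begin{equation}\label{eq-ram}
e\ \text{is even and}\ e\geq 6m .
\end{equation}

Let $\breve F$ be the completed maximal unramified extension of $F_\pfr$, with Frobenius $\sigma$. The operator $\Phi_0=\theta\mu(\pi)\sigma$ on $\gfr\otimes\breve F$ has square $\sigma^2$, so its fixed points are an $F_\pfr$-form $\mathfrak j$ of $\gfr$. Let $I$ be a simply connected semisimple $F$-group which is compact at every real place and whose Lie algebra $\ifr$ satisfies $\ifr\otimes_FF_\pfr\cong\mathfrak j$.

Such groups always exist. Take $\pi\in F$ totally positive, and a CM quadratic extension $L/F$ which is inert at $\pfr$, with conjugation $c$. Then the fixed points of $\theta\mu(\pi)c$ on $\gfr\otimes L$ form a suitable $\ifr$. In types $G_2$, $F_4$ and $E_8$ the condition at $\pfr$ is automatic, because all $p$-adic forms are split.

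The \emph{Hecke group} $\Hec$ is the image of $I(F\otimes\Afp)$ in $\Aut(\ifr\otimes\Afp)$. We give $G_k$ the $\FF_p$-structure with Frobenius $\theta\sigma$. We write $\GZip^\mu$ for the stack of $G$-zips whose Hodge parabolic $P$ has as Lie algebra the sum of the non-negative weight spaces of $\mu$. (The sign convention for $\mu$ in \cite{GK} is the opposite one.)

\subsubsection{The main result}

\begin{theorem}[see \S\S\ref{sec-tower}--\ref{sec-hecke}]\label{th-main}
There is a $k$-scheme $X_\infty=\varprojlim X_K$ with an action of $\Hec$, where $K$ runs over the sufficiently small open compact subgroups of $\Hec$, such that:
\begin{enumerate}[label=(\alph*)]
\item\label{main-a} $X_K$ is an irreducible, normal, projective variety of dimension $N$, and $X_\infty\to X_K$ is a pro-\'etale Galois cover with group $K$.
\item\label{main-b} There is a $\Hec$-stable system of smooth open subvarieties $X_K^\circ\subset X_K$, with complements of codimension at least $2$, and a $\Hec$-invariant system of smooth surjective morphisms
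\[
\zeta:X_K^\circ\longrightarrow\GZip^\mu .
\]
\item\label{main-c} The tower carries a polarized abelian scheme $A$, which is $\Hec$-equivariant up to prime-to-$p$ isogeny. Its first cohomology with $\Afp$-coefficients is the local system attached to the representation $(\ifr\otimes\Afp)^{\oplus2}$ of $K$.
\end{enumerate}
\end{theorem}

\begin{rmk}[Limits of the result]
Some ramification is needed for the construction. The local model of \S\ref{sec-versal} has an integral connection only if $m\leq e$ (Remark~\ref{rmk-griffiths}). This is Griffiths transversality, and for $e=1$ it says that $\mu$ is minuscule. We do not treat the range $m\leq e<6m$. The varieties are constructed only in characteristic $p$, and we obtain no new representations of Galois groups of number fields.
\end{rmk}

\subsection{Strata Hasse invariants and Serre's letter to Tate}
Since $\zeta$ is smooth and surjective, the group-theoretical results of \cite{GK} apply to $X_K^\circ$.

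\begin{corollary}[see \S\ref{sec-strata}]\label{cor-strata}
The preimage in $X_K^\circ$ of each stratum of $\GZip^\mu$ is non-empty and smooth, and has the same codimension. In its closure, it is the non-vanishing locus of a $\Hec$-invariant section of a line bundle pulled back from $\GZip^\mu$.
\end{corollary}

Serre \cite{Se} proved that modular forms modulo $p$ have the same Hecke eigenvalues as mod $p$ automorphic forms on a definite quaternion algebra. In \cite[\S11]{GK}, the geometric half of this is extended to Shimura varieties of Hodge type. We prove an analogue for the three types which have no Shimura variety at all.

Let $\mathscr H=H^1_{\rm dR}(A/X_K)$, and let $\omega$ be the Hodge line bundle of $A$. Let $\mathbf T$ be the spherical Hecke algebra away from a finite set of places which contains those above $p$ and those where $K$ is not hyperspecial.

\begin{theorem}[see \S\ref{sec-serre}]\label{th-serre}
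Suppose $G$ is of type $G_2$, $F_4$ or $E_8$. The same systems of eigenvalues of $\mathbf T$ occur in
\[
\bigoplus_{a,j\geq0}H^0(X_K,\mathscr H^{\otimes a}\otimes\omega^j)
\]
as in the space of locally constant functions $I(F)\backslash I(F\otimes\mathbf A_f)/K\to k$.
\end{theorem}

\subsection{Earlier work and method}
\subsubsection{Earlier work}
At ramified primes, the local models of Shimura varieties contain Schubert varieties for sums of minuscule cocharacters \cite{PR}. This is the reason to expect that ramification allows larger $\mu$. It gives nothing for $G_2$, $F_4$ and $E_8$, which have no non-zero minuscule cocharacter.

It is known that abelian schemes in characteristic $p$ can have monodromy groups which are impossible in characteristic $0$. Examples are due to B\"ultel \cite{Bu1,Bu3}, and others come from Katz's exponential sums \cite{Ka}. The idea that a large coefficient field makes room for tensor operations on $p$-divisible groups is present in B\"ultel's work. The closest predecessor of this paper is \cite{Bu2}, where he constructs Shimura-like moduli spaces in characteristic $p$ for certain minuscule data. The point of Theorem~\ref{th-main} is to have, for arbitrary $\mu$, a Hecke action, a projective model and a smooth period map together.

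Our deformation theory follows Faltings \cite[\S7]{Fa} and Kisin \cite[\S1.5]{Ki}. Krishnamoorthy--P\'al \cite{KP} combine Serre--Tate theory with Lefschetz theorems to extend abelian schemes from an ample curve, and \S\ref{sec-square} uses the same idea. Algebraization theorems for formal loci in orthogonal Shimura varieties are proved by Jiang--Shankar \cite{JS}.

\subsubsection{Method}
Let $E$ be a supersingular elliptic curve. We deform an abelian variety isogenous to $E\otimes\ifr^\vee$ in all the directions which preserve the Lie bracket in crystalline cohomology and the type $\mu$. This gives an $N$-dimensional formal germ in a Siegel moduli space. The difficulty is to show that the germ is algebraic.

The bracket is a tensor of degree three, whereas algebraicity is available only for homomorphisms of abelian schemes. We convert one into the other by constructing an abelian scheme $B$ with
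\[
H^1(B)=H^1(A)^{\otimes2}\otimes H^1(E)^\vee .
\]
Near the supersingular locus, Serre--Tate theory provides $B$. The strata Hasse invariants of \cite{GK} show that the supersingular locus is ample enough for $B$ to extend. The Hecke action is then deduced from strong approximation.

\subsection{Outline}
After fixing notation, the paper has two parts. Part~\ref{part-1} is about Siegel varieties. It proves a Lefschetz theorem for Ekedahl--Oort strata (\S\ref{sec-lef}) and uses it to construct $B$ (\S\ref{sec-tensor}). Part~\ref{part-2} contains the local theory (\S\ref{sec-local}), the varieties and their period maps (\S\ref{sec-tower}), the Hecke action (\S\ref{sec-hecke}) and the applications (\S\ref{sec-app}).

\section*{Notation}
\renewcommand{\thesubsection}{N.\arabic{subsection}}
\setcounter{subsection}{0}

\subsection{Schemes}
Put $W=W(k)$, $O=\Ocal_{F_\pfr}$ and $\breve O=O\otimes_{\ZZ_p}W$. Thus $\breve O/p=k[\pi]/\pi^e$.

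An \emph{alteration} of an integral projective variety is a generically finite surjection from a smooth connected projective variety. By \cite{dJ2}, one can choose it so that its function field contains a given finite extension and finitely many given rational maps to projective varieties become morphisms.

An \emph{arc} is a morphism from $\Spec k[[s]]$. After a finite extension of $k[[s]]$, an arc lifts along any proper surjection. A function on a reduced complete Noetherian local $k$-algebra with residue field $k$ is zero if it vanishes on all arcs through the closed point.

\subsection{Dieudonn\'e theory}
We use contravariant Dieudonn\'e crystals, with operators $\Fr$ and $\Ver$. Besides the theorems of Serre--Tate and Grothendieck--Messing, we need three results of de Jong.
\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} Over a smooth $k$-scheme, and over $k[[t_1,\dots,t_r]]$, $p$-divisible groups are equivalent to Dieudonn\'e crystals \cite[Main Th.~1]{dJ1}.
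\item\label{D2} Over a reduced $k$-scheme of finite type, the Dieudonn\'e functor is fully faithful up to isogeny \cite[Main Th.~2]{dJ1}.
\item\label{D3} Over a normal variety, a homomorphism between the generic fibers of two $p$-divisible groups extends \cite{dJ3}.
\end{enumerate}
In a moduli space of polarized abelian varieties, the locus of $p$-rank zero is projective \cite[Th.~1.1]{O1}. We write $\Def$ for the equicharacteristic deformation space of an abelian variety or $p$-divisible group.

\subsection{Realizations}
For an abelian scheme $A$, let $H(A)$ be the pair consisting of its first \'etale cohomology with $\Afp$-coefficients and its Dieudonn\'e crystal up to isogeny. A morphism between tensor constructions in such pairs has an \emph{\'etale component} and a \emph{crystalline component}. The second is required to commute with Frobenius.

Fix a supersingular elliptic curve $E/k$. Put $\Hom^0=\Hom\otimes\QQ$, $D=\End^0(E)$ and
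\[
\VV(A)=\underline{\Hom}(H(E),H(A)).
\]
If $A/k$ is supersingular, then $\Hom^0(A,E)$ is a $\QQ$-structure on both components of $\VV(A)$.

\renewcommand{\thesubsection}{\thesection.\arabic{subsection}}

\part{Hasse invariants and algebraization}\label{part-1}

Let $\Ascr_g$ be the moduli space over $k$ of principally polarized abelian varieties of dimension $g\geq2$, with level $n\geq3$ prime to $p$. In this part, $Y$ is an irreducible component of the closure of an Ekedahl--Oort (EO) stratum of $\Ascr_g$, and $A$ is the universal abelian scheme over it. We assume that $\Fr^3=0$ on $H^1_{\rm dR}(A/Y)$. By duality $\Ver^3=0$ as well. So all Newton slopes lie in $[1/3,2/3]$, and $Y$ is projective.

\section{A Lefschetz theorem for Ekedahl--Oort strata}\label{sec-lef}

\subsection{The supersingular curve}
Let $d=\dim Y$ and assume $d\geq1$. Let $Y_j\subset Y$ be the reduced closed subscheme of points whose EO stratum has dimension at most $j$. Then $Y_0$ is the set of superspecial points of $Y$, and $Y_1$ lies in the supersingular locus \cite{O2}.

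\begin{proposition}\label{prop-lef}
Let $Y'\to Y$ be an alteration, $Z$ the reduced preimage of $Y_1$, and $\widehat Y'$ the completion of $Y'$ along $Z$.
\begin{enumerate}[label=(\alph*)]
\item\label{lef-a} Every formal-rational function on $\widehat Y'$ is a rational function on $Y'$.
\item\label{lef-b} $Z$ is connected and $\pi_1(Z)\to\pi_1(Y')$ is surjective.
\end{enumerate}
\end{proposition}

\begin{proof}
The length Hasse invariants of \cite[\S5.2]{GK} restrict to sections $h_j$ of a power of $\omega$ on $Y_j$, whose zero sets are the $Y_{j-1}$. Here $0\leq j\leq d$ and $Y_{-1}=\emptyset$. Since $\omega$ is ample, suitable powers of the $h_j$ extend to sections $s_j$ of a single power of $\omega$ on $Y$. The common zero set of $s_j,\dots,s_d$ is $Y_{j-1}$. Hence
\[
(s_0:\dots:s_d):Y\longrightarrow\PP^d
\]
is a morphism. It is finite because $\omega$ is ample, and so it is surjective. The preimage of the line $x_2=\dots=x_d=0$ is $Y_1$.

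A closed subset of a variety is called G3 if every formal-rational function along it is rational. By Hironaka--Matsumura, a connected closed subset of $\PP^d$ of positive dimension is G3 \cite[Th.~3.3]{HM}. Moreover, the preimage of a G3 subset under a proper surjection of integral varieties is G3 \cite[Th.~2.7]{HM}. This proves \ref{lef-a}.

In particular the formal-rational functions form a field, so $Z$ is connected. The same holds for every connected finite \'etale cover of $Y'$, which gives \ref{lef-b}.
\end{proof}

\section{Twisted tensor squares of abelian schemes}\label{sec-tensor}

\subsection{Dieudonn\'e lattices}

\begin{lemma}\label{lem-lattice}
Let $S$ be a smooth connected projective variety. Let $\mathcal M$ be a locally free crystal on $S$, with a Frobenius structure on $\mathcal M[1/p]$ whose generic slopes lie in $[0,1]$. Over some alteration of $S$, $\mathcal M$ is isogenous to the Dieudonn\'e crystal of a $p$-divisible group.
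\end{lemma}

\begin{proof}
Let $M$ be the value of $\mathcal M$ on the Witt vectors of the perfection $S^{\rm perf}$. At the geometric generic point, the Dieudonn\'e--Manin classification gives a lattice $\Lambda$ which is stable under $\Fr$ and $p\Fr^{-1}$. We may assume $p^aM\subset\Lambda\subset M$.

On an open set where $M$ is free, the lattices of given index between $p^aM$ and $M$ are parametrized by the perfection of a projective variety \cite[Th.~8.3]{BS}. So after an alteration $\Lambda$ extends to a locally free lattice over $S^{\rm perf}$. The extension is stable under $\Fr$ and $p\Fr^{-1}$, because this can be checked at the generic point.

It remains to descend $\Lambda$ from the perfection. Let $\Spec R\subset S$ be open, and let $\tilde R$ be a $p$-adically complete smooth lift of $R$ with a Frobenius lift $\sigma$. Put $\tilde M=\mathcal M(\tilde R)$. The map $\tilde R\to W(R^{\rm perf})$ is faithfully flat, and
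\[
M/p^a=\varinjlim_r\ \sigma^{r*}\tilde M/p^a .
\]
Finitely many generators of $\Lambda/p^aM$ come from some stage $r$. At stage $r+a$ they are horizontal, since $\sigma^a$ kills differentials modulo $p^a$. Together with $p^a\sigma^{(r+a)*}\tilde M$, their lifts therefore generate a submodule which is stable under the connection and whose base change is $\Lambda$.

By faithful flatness, this submodule is projective, is stable under $\Fr$ and $\Ver$, and is determined by $\Lambda$. So for large $r$ the local submodules glue to a Dieudonn\'e crystal on the pullback by a power of Frobenius. Now apply \ref{D1}.
\end{proof}

\subsection{The abelian scheme $B$}\label{sec-square}

\begin{proposition}\label{prop-square}
There are an alteration $Y'\to Y$, an abelian scheme $B/Y'$ and an isomorphism
\[
\alpha:H(B)\xrightarrow{\ \sim\ }H(A)\otimes\VV(A)
\]
with the following property. At every superspecial point $y\in Y'(k)$, both components of $\alpha_y$ are induced by one quasi-isogeny $A_y\otimes\Hom^0(A_y,E)^\vee\to B_y$.
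\end{proposition}

\begin{proof}
The case $d=0$ is trivial, so let $d\geq1$. The slopes of $H(A)\otimes\VV(A)$ have the form $s+s'-1/2$ with $s,s'\in[1/3,2/3]$, so they lie in $[1/6,5/6]$. By Lemma~\ref{lem-lattice}, over an alteration $Y'$ there is a $p$-divisible group $\Ycal$ with this isocrystal. The polarizations of $A$ and $E$ give an alternating form on $H(A)\otimes\VV(A)$. We multiply it by a power of $p$ so that it defines an isogeny $\Ycal\to\Ycal^\vee$. Let $Z$ be as in Proposition~\ref{prop-lef}.

\emph{Step 1: Construction over $Z$.} By the uniformization of the supersingular locus \cite[Th.~6.30]{RZ}, $A$ is quasi-isogenous to $E^g$ \'etale locally on $Z$. So $\mathsf L=\underline{\Hom}^0(A,E)$ is an \'etale locally constant sheaf of $\QQ$-vector spaces on $Z$. It has a positive definite form, given by the Rosati pairing.

Locally, $A\otimes\mathsf L^\vee$ is thus a polarized abelian scheme up to isogeny, and its realizations are canonically $H(A)\otimes\VV(A)$. By \ref{D2}, the identification of crystals comes from a unique quasi-isogeny between its $p$-divisible group and $\Ycal$. In its isogeny class there is a unique abelian scheme whose $p$-divisible group is $\Ycal$ and whose prime-to-$p$ cohomology lattice is the tensor construction in those of $A$ and $E$.

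This abelian scheme has a polarization of fixed $p$-power degree. It also has a level $n$ structure, induced by that of $A$ and a fixed one on $E$. By uniqueness, the local classifying maps glue to a morphism from $Z$ to a quasi-projective fine moduli space $\Ascr'$. We obtain $B_Z$, an isomorphism $B_Z[p^\infty]\cong\Ycal|_Z$, and $\alpha$ over $Z$. The required property holds at all points of $Z$, and these include the superspecial points.

\emph{Step 2: Algebraization.} By Serre--Tate, $\Ycal$ lifts $B_Z$ and its polarization to all infinitesimal neighborhoods of $Z$. This gives a morphism $\widehat Y'\to\Ascr'$. Embed $\Ascr'$ in a projective space. The ratios of the coordinates are formal-rational functions, so they are rational by Proposition~\ref{prop-lef}\ref{lef-a}. A rational function which lies in $\widehat\Ocal_{Y',z}$ lies in $\Ocal_{Y',z}$. Hence the formal morphism comes from a morphism $U\to\Ascr'$ on an open neighborhood $U$ of $Z$. Let $B/U$ be the resulting abelian scheme.

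\emph{Step 3: The crystalline component.} For each $r$, the isomorphism $B[p^r]\cong\Ycal[p^r]$ over $\widehat Y'$ is a formal section of a vector bundle on $U$. Its coordinates in a rational frame are rational functions, again by Proposition~\ref{prop-lef}\ref{lef-a}. So we get an isomorphism $B[p^\infty]\cong\Ycal$ at the generic point, which agrees with the formal one.

In particular $B$ has $p$-rank zero, so after a further alteration it extends to all of $Y'$. We replace $Z$ by its preimage. By \ref{D3} the isomorphism $B[p^\infty]\cong\Ycal$ extends as well.

\emph{Step 4: The \'etale component.} Both sides are now local systems on $Y'$, and we have an isomorphism between their restrictions to $Z$. It extends by Proposition~\ref{prop-lef}\ref{lef-b}.
\end{proof}

\subsection{Rational tensors}
In this subsection $A$ is an arbitrary polarized abelian scheme.

\begin{definition}
A \emph{tensor} on $A$ is a morphism $\VV(A)\oplus\mathbf 1\to\underline{\End}\,H(A)$. If $A/k$ is superspecial, a tensor is \emph{rational} when both of its components are induced by one $\QQ$-linear map $\Hom^0(A,E)\oplus\QQ\to\End^0(A)$. A tensor over a smooth connected variety is \emph{rational} when it is so at every superspecial point.
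\end{definition}

The summand $\mathbf 1$ is included so that endomorphisms count as tensors.

\begin{lemma}\label{lem-unique}
Over a smooth connected variety which has a superspecial point, a rational tensor is determined by its \'etale component.
\end{lemma}

\begin{proof}
At a superspecial point the \'etale component determines the $\QQ$-linear map, and hence the crystalline component. A horizontal section is determined by its value at one point.
\end{proof}

\begin{proposition}\label{prop-extend}
Let $X$ be an integral closed subvariety of a fine moduli space of polarized abelian varieties, with $\Fr^3=\Ver^3=0$ on $H^1_{\rm dR}(A/X)$. Let $a$ be an arc in $X$ with dense image and superspecial closed point. Let $\tau_0$ be a rational tensor at the closed point whose crystalline component extends along $a$.

Then there are an alteration $S\to X$, a lift to $S$ of a finite cover of $a$, and a rational tensor $\tau$ over $S$ whose value at the closed point of the lift is $\tau_0$.
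\end{proposition}

\begin{proof}
The $p$-rank is zero on $X$, so $X$ is projective. By Zarhin's trick, over an alteration $S$ the abelian scheme $(A\times A^\vee)^4$ has a principal polarization and a level structure. It has the same superspecial points as $A$. We may extend $\tau_0$ to it by zero and project back to $A$ at the end. So assume that $A$ is pulled back along a map $S\to\Ascr_g$.

The image lies in a component $Y$ of the closure of the EO stratum of the generic fiber, and $\Fr^3=0$ on $Y$. After another alteration, $S$ maps to the variety $Y'$ of Proposition~\ref{prop-square}. Lift a finite cover of $a$ to $S$.

By the property of $\alpha$ at superspecial points, $\tau_0$ is the realization of an element $\psi_0\in\Hom^0(A,B\times A)$ at the closed point. Its crystalline realization extends along the arc. By \ref{D1}, Serre--Tate and Grothendieck's existence theorem, $\psi_0$ extends to a quasi-homomorphism $\psi$ over $k[[s]]$.

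The arc has dense image, so $k(S)\subset k((s))$. Schemes of homomorphisms between abelian varieties are unramified, so $\psi$ is defined over a finite extension of $k(S)$. After a last alteration, $\psi$ is defined over $k(S)$, and it extends over $S$ because $S$ is normal. Let $\tau$ be its realization composed with $\alpha^{-1}$. This tensor is rational by the property of $\alpha$.
\end{proof}

\part{Griffiths--Schmid varieties}\label{part-2}

We return to the data of \S\ref{sec-data}. In \S\ref{sec-local} we construct the formal germ and characterize the arcs which lie on it. In \S\ref{sec-tower} we algebraize it and define $\zeta$. The proof of Theorem~\ref{th-main} ends in \S\ref{sec-hecke}.

\section{Lie crystals}\label{sec-local}

\subsection{Definition and types}\label{sec-types}
Since $p>h$, the Killing form of $\gfr\otimes\ZZ_p$ is perfect. The associated Casimir element acts as the identity on $\gfr$, and it acts as zero on Lie algebra cohomology. Hence $H^i(\gfr_k,\gfr_k)=0$ for all $i$. In particular $\gfr_k$ has trivial center, its deformations are trivial, and its automorphism group is smooth. The identity component of this group is $G_k$, and the components correspond to the diagram automorphisms \cite{St}.

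An \emph{orientation} of a form of $\gfr$ is a $G$-orbit of local isomorphisms with $\gfr$. All trivializations below respect the given orientations.

\begin{definition}
A \emph{Lie crystal} over $k[[t_1,\dots,t_r]]$ consists of a $p$-divisible group $\Xcal$ with $O$-action, and a horizontal $O$-bilinear Lie bracket on its Dieudonn\'e module $\Lfr$, such that:
\begin{enumerate}[label=(\alph*)]
\item The operator $\Phi=\pi^{-e/2}\Fr$ preserves the bracket.
\item The closed fiber is an oriented Lie algebra isomorphic to $\gfr\otimes\breve O$, and on it $\Phi\in G(\breve F)\theta\sigma$.
\end{enumerate}
\end{definition}

By the Cartan decomposition, a Lie crystal over $k$ has a trivialization in which
\begin{equation}\label{eq-normal}
\Phi=g\,\theta\,\nu(\pi)\,\sigma,\qquad g\in G(\breve O),
\end{equation}
for a unique dominant cocharacter $\nu$. We call $\nu$ its \emph{type}. The same definition applies at any geometric point.

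In this trivialization, the Hodge filtration $\Fil\subset\Lfr/p=\gfr\otimes k[\pi]/\pi^e$ is the image of the lattice $\pi^{e/2}\nu(\pi)^{-1}\gfr[[\pi]]$. Let $\mathsf O_\nu$ be its orbit under $G(k[\pi]/\pi^e)$ in the Grassmannian of $\Lfr/p$. These orbits are the images of the Schubert cells in the affine Grassmannian of $G$. So they are distinct, $\mathsf O_\nu$ is smooth of dimension $\langle2\rho,\nu\rangle$, and its closure is the union of the $\mathsf O_{\nu'}$ with $\nu'\leq\nu$. Since $\gfr_k$ has trivial center, the operators
\begin{equation}\label{eq-basis}
\pi^j\ad X_\alpha,\qquad 0\leq j<-\langle\alpha,\nu\rangle,
\end{equation}
give linearly independent tangent vectors at $\Fil$. They therefore form a basis of the tangent space of $\mathsf O_\nu$.

\subsection{The versal family}\label{sec-versal}
Let $\Xcal_0$ be the Lie crystal over $k$ given by \eqref{eq-normal}. Let $R=k[[t_{\alpha,j}]]$, with one variable for each element of \eqref{eq-basis}. Extend $\sigma$ to $\breve O[[t]]$ by $t_{\alpha,j}\mapsto t_{\alpha,j}^p$. Writing $x_\alpha$ for the root subgroups, put
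\begin{equation}\label{eq-family}
\Lfr=\gfr\otimes\breve O[[t]],\qquad u=\prod_{\alpha,j}x_\alpha(\pi^jt_{\alpha,j}),\qquad \Fr=\pi^{e/2}\,u\,g\,\theta\,\nu(\pi)\,\sigma .
\end{equation}
Write $\Fr=u\Fr_0\sigma$. It is horizontal for a connection $d+\eta$ exactly when
\begin{equation}\label{eq-connection}
\eta=-du\,u^{-1}+u\Fr_0\,\sigma^*(\eta)\,\Fr_0^{-1}u^{-1}.
\end{equation}
On differentials, $\sigma^*$ is divisible by $p$ and raises the $t$-adic order. Since $p\Fr_0^{-1}$ is integral, iteration gives a unique solution $\eta$, and it is integral. It takes values in $\ad\gfr$, so the bracket and the Killing form are horizontal.

The curvature satisfies the homogeneous form of \eqref{eq-connection}, so it vanishes. Modulo $p$, the image of $\Fr$ is a quotient of a Frobenius pullback, and the cokernel of $\Fr$ embeds in one by $\Ver$. So the connection is topologically quasi-nilpotent. By \ref{D1} we get a Lie crystal $\Xcal_R$ over $R$, which has type $\nu$ at every point.

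Its Hodge filtration is constant and $\eta\equiv-du$ modulo $(t)$. By \eqref{eq-basis}, the Kodaira--Spencer map at the origin is an isomorphism onto the tangent space of $\mathsf O_\nu$. In particular, $\Spf R$ is a closed formal subscheme of $\Def(\Xcal_0)$.

\begin{rmk}\label{rmk-griffiths}
Let $\nu=\mu$, let $\alpha$ be the lowest root, and set all variables other than $t=t_{\alpha,0}$ equal to zero. The coefficient of $t^{p-1}dt$ in the solution of \eqref{eq-connection} is $p\pi^{-m}$ times a primitive vector. So the connection can be integral only if $m\leq e$.
\end{rmk}

\begin{proposition}\label{prop-arcs}
Let $\Xcal$ be a Lie crystal over $k[[s]]$ with closed fiber $\Xcal_0$ and generic type $\nu$. Then the corresponding arc in $\Def(\Xcal_0)$ lies in $\Spf R$.
\end{proposition}

\begin{proof}
Suppose we have a local map $a:R\to k[[s]]$ and an isomorphism of deformations $a^*\Xcal_R\cong\Xcal$ modulo $s^n$. For $n=1$ any $a$ will do. We will change $a$ by a multiple of $s^n$ so that the isomorphism lifts modulo $s^{n+1}$.

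Let $\mathcal D$ be the $p$-adically completed divided power envelope of $k[s]/s^n$ in $W[s]$. The values of the two crystals on $\mathcal D$ are identified. The ring $\mathcal D$ embeds in $W[1/p][[s]]$, where a horizontal tensor is determined by its value at $s=0$. So the identification respects the $O$-actions and the brackets.

Give the ideal $(s^n)\subset k[s]/s^{n+1}$ the trivial divided powers, and specialize along $\mathcal D\to k[s]/s^{n+1}$. We get one Lie algebra over $k[s,\pi]/(s^{n+1},\pi^e)$ with two Hodge filtrations, which agree modulo $s^n$.

For both families, the Lie algebra $\Lfr/p$ can be trivialized over $k[[s]]$. The Hodge filtration is then a $k[[s]]$-point of $\mathsf O_\nu$, because both of its geometric fibers lie in $\mathsf O_\nu$. Hence our two filtrations are points of $\mathsf O_\nu(k[s]/s^{n+1})$, and they differ by a tangent vector of $\mathsf O_\nu$.

Replacing $a$ by $a+s^nv$ moves the filtration of $a^*\Xcal_R$ by the Kodaira--Spencer image of $v$. So we can make the two filtrations equal. By Grothendieck--Messing the isomorphism then lifts. The proposition follows by passing to the limit.
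\end{proof}

\section{The varieties and their period maps}\label{sec-tower}

\subsection{The formal germ}
The isogeny class $E\otimes\ifr^\vee$ has realizations $H(E)\otimes_\QQ\ifr$. It is polarized by the positive definite form $-\tr_{F/\QQ}\circ\,\mathrm{Killing}$. Its \emph{structure tensors} are a finite set of generators of $D\otimes F$, together with the rational tensor
\[
\tau_0:\Hom^0(E\otimes\ifr^\vee,E)=D\otimes\ifr\longrightarrow\End^0(E\otimes\ifr^\vee),
\]
where $\tau_0(\delta\otimes x)$ acts on cohomology as $\frac12\tr(\delta)\,(1\otimes\ad x)$. An automorphism of the \'etale realization fixes the structure tensors if and only if it has the form $1\otimes\gamma$, with $\gamma$ an $F$-linear Lie algebra automorphism of $\ifr\otimes\Afp$.

We choose a member $A_0$ of this isogeny class by specifying its Dieudonn\'e module $M$. Since $e$ is even, the crystalline cohomology of $E$ tensored with $F_\pfr$ has an $\breve F$-basis $e_1,e_2$ with $\Fr e_i=\pi^{e/2}e_i$. Identify $\ifr\otimes_F\breve F$ with $\gfr\otimes\breve F$, so that Frobenius becomes $\Phi_0$. Put
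\[
M_\pfr=(\breve Oe_1\oplus\breve Oe_2)\otimes_{\breve O}(\gfr\otimes\breve O).
\]
At the other primes above $p$, take the Dieudonn\'e module of $E$ tensored with any $\ZZ_p$-lattice. Then
\[
A_0[p^\infty]=\Xcal_0^2\times\Xcal_0',
\]
where $\Xcal_0$ is the Lie crystal \eqref{eq-normal} with $g=1$ and $\nu=\mu$, and $\Xcal_0'$ is a power of $E[p^\infty]$. The order $M_2(O)\subset D\otimes F_\pfr$ acts on $\Xcal_0^2$. From $\Phi_0^2=\sigma^2$ we get $\Fr^2M=pM$, so $A_0$ is superspecial. We scale the polarization to make it integral.

Let $R$ be the ring of \S\ref{sec-versal} for $\Xcal_0$. It has dimension $N$. The polarization extends to the deformation $\Xcal_R^2\times\Xcal_0'$, since $u$ preserves the Killing form. We thus obtain a polarized abelian scheme over $R$, along which the crystalline components of the structure tensors extend. In \eqref{eq-family}, both $\Fr$ and $\Ver$ are divisible by $\pi^{e/2-m}$. By \eqref{eq-ram} we have $3(e/2-m)\geq e$, so $\Fr^3=\Ver^3=0$ on de Rham cohomology.

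\subsection{Algebraization}
Let $\Ascr_\infty$ be the moduli space of abelian varieties up to prime-to-$p$ isogeny, with a polarization of the same $p$-degree as that of $A_0$, and an isometry of the \'etale realization with that of $A_0$. The symplectic group over $\Afp$ acts on $\Ascr_\infty$, and it contains $\Hec$ as a closed subgroup. Fix a small open compact subgroup $\tilde K$ of the symplectic group.

Since $R$ is strictly henselian, we get a morphism $f:\Spec R\to\Ascr_\infty$. Let $\XX$ be the reduced closure of its image, and let $X$ be the image of $\XX$ in $\Ascr_\infty/\tilde K$. Then $X$ is an integral projective variety. The stabilizer $\Pi$ of $\XX$ in $\tilde K$ is the Galois group of the pro-\'etale cover $\XX^{\rm norm}\to X^{\rm norm}$ of normalizations. It is a quotient of the fundamental group of a projective variety, so it is topologically finitely generated.

There is an arc $a$ through the origin of $\Spec R$ whose image in $X$ is dense. Indeed, it suffices that countably many non-zero elements of $R$ do not vanish on $a$, and Baire's theorem applies to $(sk[[s]])^N$. By Proposition~\ref{prop-extend}, the structure tensors extend to rational tensors over an alteration $S\to X$. Along the lifted arc they agree with the tensors coming from $R$, since both are horizontal and they have the same value at the origin. We will enlarge $S$ whenever necessary.

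\begin{lemma}\label{lem-open}
The group $K_0=\Pi\cap\Hec$ is open in $\Pi$.
\end{lemma}

\begin{proof}
An open subgroup $\Pi'\subset\Pi$ fixes the \'etale components of the structure tensors, because they extend over $S$. So $\Pi'\subset\Aut(\ifr)(F\otimes\Afp)$. The image of $I(F_v)$ is an open normal subgroup of $\Aut(\ifr)(F_v)$, of index bounded independently of $v$. Since $\Pi'$ has only finitely many open subgroups of each index, an open subgroup of $\Pi'$ lies in these images for all $v$. It then lies in $\Hec$.
\end{proof}

\begin{lemma}\label{lem-descent}
Let $X'=\XX^{\rm norm}/K_0$.
\begin{enumerate}[label=(\alph*)]
\item\label{des-a} Over $X'$ one has $A[p^\infty]=\Xcal^2\times\Xcal'$, where $\Xcal$ has an $O$-action and $\Xcal'$ is constant along every arc.
\item\label{des-b} The Dieudonn\'e module $\Lfr$ of $\Xcal$ over $X'^{\,\rm perf}$ has a Lie bracket, which is induced by the structure tensors over $S$. It is preserved by every element of $\Hec$ that stabilizes $\XX$.
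\item\label{des-c} The Lie algebra $\Lfr/p$ is \'etale locally constant, with fiber $\gfr\otimes k[\pi]/\pi^e$.
\end{enumerate}
\end{lemma}

\begin{proof}
The action of $D\otimes F$ on $A$ is defined over $X'$, because $K_0$ fixes its \'etale realization. Along the dense arc $a$, the order $M_2(O)$ acts on the $p$-divisible group. By \ref{D3} it does so over $X'$, which gives the decomposition. For the same reason, $\Fr^2/p$ defines an isomorphism $\Xcal'\cong\Xcal'^{(p^2)}$. By iteration, $\Xcal'$ is constant along any arc modulo $s^{p^{2r}}$ for all $r$. This proves \ref{des-a}.

Evaluation at $e_1$ identifies the $\pfr$-component of the $D$-linear part of $\VV(A)$ with $\Lfr[1/p]$, and it carries Frobenius to $\Phi$. Let $\tau$ be the extension of $\tau_0$ over $S$, and define $[x,y]=\tau(x)\circ y$. Along $a$ this is the bracket of \eqref{eq-family}. So it is an integral Lie bracket over $S$.

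Let $\Omega$ be an algebraic closure of $k(\XX)$, and embed $k(S)$ in it compatibly with the arc. Let $\gamma$ be an automorphism of $\Omega$ which acts on $\XX$ through an element of $\Hec$. There is a prime-to-$p$ quasi-isogeny between $\gamma^*A$ and $A$. Using it, $\gamma^*\tau$ becomes a rational tensor on $A$ over some alteration of $X$, with the same \'etale component as $\tau$. Every alteration of $X$ has a superspecial point. So $\gamma^*\tau=\tau$ by Lemma~\ref{lem-unique}.

This gives the invariance in \ref{des-b}. It also shows that the Witt components of the structure constants lie in $k(X')^{\rm perf}$. They are regular over $S^{\rm perf}$, hence over $X'^{\,\rm perf}$ by normality.

Let $\Delta$ be the discriminant of the Killing form of $\Lfr$ in a local basis. Then $\sigma(\Delta)=\det(\Phi)^2\Delta$. The determinant of $\Phi$ is a unit, because the dimension of $\Xcal$ is half its height. Modulo $\pi$, the function $\Delta$ is generically non-zero and $\Delta^p$ is a unit multiple of $\Delta$. So $\Delta$ is a unit.

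The Casimir element acts as the identity at the generic point, hence everywhere. As in \S\ref{sec-types}, the adjoint cohomology of every fiber of $\Lfr/\pi$ vanishes. So the scheme of isomorphisms from a given fiber of $\Lfr/p$ to $\Lfr/p$ is smooth over the base, and $\Lfr/p$ is \'etale locally constant. Since $X'$ is connected, \ref{des-c} follows.
\end{proof}

The orientations of $\Lfr/\pi$ form a finite \'etale cover of $X'$. It is the identity cover if the Dynkin diagram has no symmetry. Since $R$ is normal and $\Xcal_R$ is oriented, $f$ lifts to the pullback of this cover to $\XX^{\rm norm}$.

\begin{definition}
Let $X_\infty$ be the connected component of this pullback which contains the lift of $f$. Let $x_0\in X_\infty(k)$ be the image of the closed point.
\end{definition}

Every sufficiently small open subgroup $K\subset K_0$ preserves $X_\infty$, and we put $X_K=X_\infty/K$. This is a connected finite \'etale cover of $X^{\rm norm}$. So it is an irreducible, normal, projective variety. We will see in \S\ref{sec-hecke} that $K$ is open in $\Hec$.

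\subsection{Local structure}
The outer class of $\Phi$ is locally constant on $X_K$. So the fiber $\Xcal_x$ is a Lie crystal for every $x\in X_K(k)$. Let $R_x$ be the ring attached to it in \S\ref{sec-versal}. We view $\Spf R_x$ as a closed formal subscheme of $\Def(A_x)$, through the deformation $\Xcal_{R_x}^2\times\Xcal'_x$.

The generic type on $X_K$ is $\mu$. By the closure relations among the $\mathsf O_\nu$, every point has type $\leq\mu$, and the locus of each type is locally closed. The locus $X_K^\circ$ of type $\mu$ is open.

\begin{proposition}\label{prop-smooth}
The variety $X_K$ has dimension $N$, and the complement of $X_K^\circ$ has codimension at least $2$. For $x\in X_K^\circ(k)$ one has $\widehat\Ocal_{X_K,x}=R_x$. In particular $X_K^\circ$ is smooth.
\end{proposition}

\begin{proof}
Let $x$ have type $\nu$, and consider an arc through $x$ in the locus of type $\nu$. After a finite extension it lifts to $S$, where the bracket is a morphism of crystals. So the pullback of $\Xcal$ is a Lie crystal over $k[[s]]$ with closed fiber $\Xcal_x$. By Proposition~\ref{prop-arcs} and Lemma~\ref{lem-descent}\ref{des-a}, the arc maps into $\Spf R_x$.

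Thus the completion at $x$ of the reduced locus of type $\nu$ maps into $\Spf R_x$. The map is finite, so this locus has dimension at most $\langle2\rho,\nu\rangle$. If $\nu<\mu$, then $\mu-\nu$ is a non-zero sum of positive coroots, and this number is at most $N-2$. It also follows that $\dim X\leq N$. Equality holds because the completion of $X$ at the image of $x_0$ contains $\Spf R$.

Now let $\nu=\mu$. The ring $\widehat\Ocal_{X_K,x}$ is the normalization of a formal branch of $X$. That branch has dimension $N$ and lies in $\Spf R_x$, so it equals $\Spf R_x$, which is already normal.
\end{proof}

\subsection{The zip period map}\label{sec-zeta}
From now on $\Lfr/p$ denotes the de Rham realization of $\Xcal$ over $X_K^\circ$ itself. Over $R_x^{\rm perf}$, the bracket of Lemma~\ref{lem-descent} equals that of \eqref{eq-family}, since the two agree along all arcs. So the structure constants modulo $p$ lie in $\Ocal_x^{\rm perf}\cap R_x=\Ocal_x$. Hence $\Lfr/p$ is a Lie algebra over $\Ocal_{X_K^\circ}[\pi]/\pi^e$.

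Put $\mathfrak l=\Lfr/\pi$. For $|i|\leq m$, let
\[
\mathcal C^i=\{y\in\Lfr/p\ |\ \pi^{e/2-i}y\in\Fil\},
\]
and let $C^i$ be its image in $\mathfrak l$. For $y\in\mathcal C^i$, the element $\Fr y$ is divisible by $\pi^{e/2+i}$. Since $e/2+i<e$, the quotient is well defined modulo $\pi$. Call it $\varphi_i(y)$, and let $D_i\subset\mathfrak l$ be the span of all the $\varphi_i(y)$.

These objects can be computed over $R_x$ from \eqref{eq-family}. Let $\gfr_j$ be the weight spaces of $\mu$, and let $z\in G(R_x)$ be the reduction of $ug$ modulo $\pi$. Then
\begin{equation}\label{eq-zip}
C^i=\bigoplus_{j\geq i}\gfr_j,\qquad D_i=z\,\theta\Bigl(\bigoplus_{j\leq i}\gfr_j\Bigr),\qquad \varphi_i=z\,\theta\sigma:(\gr_C^i)^{(p)}\xrightarrow{\ \sim\ }\gr^D_i .
\end{equation}
Consider the $G$-torsor of oriented trivializations of $\mathfrak l$, its two reductions defined by $C^\bullet$ and $D_\bullet$, and the maps $\varphi_i$. By \eqref{eq-zip} they form a $G$-zip over every $R_x$. By faithful flatness they form one over $X_K^\circ$. This defines $\zeta$.

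\begin{proposition}\label{prop-zeta}
The morphism $\zeta:X_K^\circ\to\GZip^\mu$ is smooth and surjective. Some fiber of $A$ over $X_K^\circ$ is not supersingular.
\end{proposition}

\begin{proof}
Since $\theta$ inverts $\mu$, both parabolics of the zip datum equal $P$. By \cite[Th.~1.5]{PWZ2}, we have $\GZip^\mu=[\mathcal E\backslash G]$. Here $\mathcal E$ is the group of pairs $(a,b)\in P\times P$ whose Levi components satisfy $\theta\sigma(\bar a)=\bar b$, acting by $z\mapsto azb^{-1}$. On $R_x$, the map $\zeta$ is given by $z$.

The differential of Frobenius vanishes, so $\Lie\mathcal E$ contains $\Lie P\times0$. The derivatives of $z$ with respect to the $t_{\alpha,0}$ give the right translates of the $X_\alpha$ with $\langle\alpha,\mu\rangle<0$. These span a complement to $\Lie P$. So $\zeta$ is smooth, and its image is open.

At $x_0$ we have $z=1$. By Lang's theorem the orbit of $1$ is $P$, which is closed. There is only one closed orbit, and it lies in the closure of every orbit \cite[Th.~6.2]{PWZ1}. So $\zeta$ is surjective.

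The operator $\pi^m\Phi$ modulo $\pi$ is the composite $\mathfrak l\to\gr_C^{-m}\to D_{-m}\subset\mathfrak l$, so it depends only on the zip. If $z$ represents the longest element of the Weyl group, this operator maps the lowest root line onto itself. At a point with this zip, $\Phi$ therefore has a negative slope, and $A$ is not supersingular.
\end{proof}

\section{The Hecke action}\label{sec-hecke}

\subsection{Self-isogenies}
Let $\Sigma'$ be the stabilizer of $\XX$ in $\Hec$. It is a closed subgroup, and $K_0=\Sigma'\cap\tilde K$ is open in it. By Lemma~\ref{lem-descent}\ref{des-b}, it acts on the cover of $\XX^{\rm norm}$ given by the orientations. Let $\Sigma\subset\Sigma'$ be the stabilizer of the component $X_\infty$. It is open in $\Sigma'$, hence closed in $\Hec$.

Let $U_p\subset I(F\otimes\QQ_p)$ be the stabilizer of the lattice $M$. It is open and compact. Put $\Gamma=I(F)\cap U_p$.

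\begin{lemma}\label{lem-gamma}
The image of $\Gamma$ in $\Hec$ lies in $\Sigma$ and fixes $x_0$.
\end{lemma}

\begin{proof}
An element of $\Gamma$ is a prime-to-$p$ self-quasi-isogeny of $A_0$ which preserves the polarization. So the corresponding Hecke operator fixes the point of $\Ascr_\infty$ below $x_0$. It acts on the formal neighborhood of that point through an automorphism of $A_0[p^\infty]$. This automorphism preserves the decomposition, the bracket and the orientation. By Proposition~\ref{prop-arcs}, it sends arcs in $\Spf R$ to arcs in $\Spf R$. So it preserves $\Spf R$, and with it $\XX$, $X_\infty$ and $x_0$.
\end{proof}

\subsection{Monodromy}

\begin{proposition}\label{prop-hecke}
One has $\Sigma=\Hec$.
\end{proposition}

\begin{proof}
Choose a prime $\ell\neq p$ such that $I$ is split at all places above $\ell$. Let $K\subset\Sigma$ be a small open subgroup of $K_0$, and let $K_\ell$ be its image in $\Aut(\ifr\otimes\QQ_\ell)$.

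The group $K_\ell$ is the $\ell$-adic monodromy group of $A/X_K$. If it were finite, all fibers of $A$ would be isogenous \cite[Th.~2.1]{O1}. This contradicts Proposition~\ref{prop-zeta}, since $A_0$ is supersingular. So $\mathfrak k=\Lie K_\ell$ is a non-zero subalgebra of $\ifr\otimes\QQ_\ell$.

By Lemma~\ref{lem-gamma}, $\Gamma$ commensurates $K$, so it normalizes $\mathfrak k$. By weak approximation, $\Gamma$ is dense in $I(F\otimes\QQ_\ell)$. Hence $\mathfrak k$ is an ideal, and it contains $\ifr\otimes_FF_v$ for some $v\mid\ell$.

Next we remove the components away from $\ell$. Choose a topologically finitely generated pro-$\ell$ subgroup $Q\subset K$ with open image in $K_\ell$. For $\ell'\neq\ell$, the image of $Q$ in $GL(\ifr\otimes\QQ_{\ell'})$ is finite. By Jordan's theorem it has an abelian subgroup whose index is bounded independently of $\ell'$. Since $Q$ is finitely generated, some open subgroup $Q'$ has abelian image for all $\ell'\neq\ell$. The closed commutator subgroup of $Q'$ is trivial away from $\ell$, and its Lie algebra is $[\mathfrak k,\mathfrak k]=\mathfrak k$.

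Thus the preimage of $\Sigma$ in the factor $I(F_v)$ is open. It is normalized by the dense subgroup $\Gamma$, so it is normal. As $I$ is split and simply connected over $F_v$, this preimage is all of $I(F_v)$. By strong approximation, $\Gamma\cdot I(F_v)$ is dense in $I(F\otimes\Afp)$. Since $\Sigma$ is closed, $\Sigma=\Hec$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-main}]
By Proposition~\ref{prop-hecke}, $\Hec$ acts on $X_\infty$, and $K_0=\Hec\cap\tilde K$ is open in $\Hec$. Parts \ref{main-a} and \ref{main-c} follow from the construction and Proposition~\ref{prop-smooth}. By Lemma~\ref{lem-descent}\ref{des-b}, the action preserves $\Xcal$ with its bracket and orientation. So it preserves $X_K^\circ$ and $\zeta$, and \ref{main-b} follows from Propositions~\ref{prop-smooth} and~\ref{prop-zeta}.
\end{proof}

\section{Hasse invariants and systems of Hecke eigenvalues}\label{sec-app}

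\subsection{Proof of Corollary~\ref{cor-strata}}\label{sec-strata}
The first assertion holds because $\zeta$ is smooth and surjective. For the same reason, the closure of the preimage of a stratum is the preimage of its closure.

Let $\chi$ be the sum of the fundamental weights attached to the simple roots outside the Levi subgroup $L$ of $P$. Its non-zero pairings with coroots have absolute value between $1$ and $h-1\leq p-1$. So a multiple of $\chi$, with the appropriate sign, is a $(p,L)$-admissible character in the sense of \cite{GK}. By \cite[Th.~I.1.1]{GK}, each stratum of $\GZip^\mu$ is the non-vanishing locus, in its closure, of a section of a power of the associated line bundle. The pullbacks of these sections along $\zeta$ have the required properties.\qed

\subsection{Proof of Theorem~\ref{th-serre}}\label{sec-serre}
The argument follows \cite{Se} and \cite[\S11]{GK}. In types $G_2$, $F_4$ and $E_8$ we have $\Aut(\ifr)=I$ and $\Hec=I(F\otimes\Afp)$.

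An element of $\Hec$ which fixes $x_0$ is induced by a prime-to-$p$ self-quasi-isogeny of $A_0$. This quasi-isogeny preserves the structure tensors and the lattice $M$, so it lies in $\Gamma$. With Lemma~\ref{lem-gamma}, this shows that the Hecke orbit of $x_0$ in $X_K$ is the finite set $\Xi=\Gamma\backslash\Hec/K$. The group $\Gamma$ acts freely on $\Hec/K$, since $K$ acts freely on $X_\infty$.

For a finite-dimensional smooth $k$-representation $V$ of $U_p$, let $\mathcal S(V)$ be the space of $\Gamma$-equivariant maps $\Hec/K\to V$. The functor $\mathcal S$ is exact. By weak approximation,
\[
I(F)\backslash I(F\otimes\mathbf A_f)/K=\Gamma\backslash(U_p\times\Hec)/K .
\]
So the systems of eigenvalues in the locally constant functions on this space are those which occur in some $\mathcal S(V)$. By exactness, it suffices to consider irreducible $V$.

Let $\mathscr V=\mathscr H^{\otimes a}\otimes\omega^j$, and let $\mathcal I$ be the ideal sheaf of $\Xi$. Since $X_K$ is integral, a non-zero eigensection of $\mathscr V$ has a finite order of vanishing $r$ along $\Xi$. Its leading term is a non-zero eigenvector in
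\[
H^0(X_K,\mathcal I^r/\mathcal I^{r+1}\otimes\mathscr V)=\mathcal S\bigl(\mathrm{Sym}^r(T_{x_0}^\vee)\otimes\mathscr V_{x_0}\bigr).
\]
Here $U_p$ acts on $T_{x_0}$ and $\mathscr V_{x_0}$ through its finite image in $GL(M/pM)$. This proves one inclusion.

Conversely, let $V$ be irreducible. The kernel of $U_p\to GL(M/pM)$ is a normal pro-$p$ subgroup, so it acts trivially on $V$. Every irreducible representation of a finite group is a subquotient of a tensor power of a faithful one. So $V$ is a subquotient of $\mathscr H_{x_0}^{\otimes a}$ for some $a$.

Take $j$ divisible by the order of the character $\omega_{x_0}$. Since $\omega$ is ample, the restriction map
\[
H^0(X_K,\mathscr H^{\otimes a}\otimes\omega^j)\longrightarrow\mathcal S(\mathscr H_{x_0}^{\otimes a})
\]
is surjective when $j$ is large. It is $\mathbf T$-equivariant and its source is finite-dimensional. So every system of eigenvalues in $\mathcal S(V)$ occurs in the source.\qed

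\end{document}
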